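# Small Dirac standing waves attract all small solutions for generic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three dimensional nonlinear Dirac equation with a matrix potential and a fixed gauge invariant nonlinearity whose cubic part is not zero. For an open and dense set of potentials, with any number of eigenvalues, every small solution is global and splits asymptotically into one standing wave and one dispersive wave. The data carry no weight. For a cubic nonlinearity they belong to $H^s$, with any $s>1$.

The main step is a proof that the nonlinear Fermi golden rule, a hypothesis in earlier work, holds generically at every order. For two eigenvalues we also decide which standing waves are stable, and we find stable directions for the others. An example shows that exceptional potentials exist.

## Introduction

This paper concerns the large time behavior of small solutions $\psi:\mathbb R\times\mathbb R^3\to\mathbb C^4$ of
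$$i\partial_t\psi=(D_m+V)\psi+\nabla F(\psi).\tag{NLDE}$$
Here $D_m=\alpha\cdot P+m\beta$, with $P=-i\nabla$, $m>0$ and the standard Dirac matrices [Th]. The potential $V$ takes Hermitian values, $F$ is real and gauge invariant, and the gradient refers to the real scalar product of $\mathbb C^4$. As in [B1], a localized solution $e^{-iEt}S(x)$ is called a *particle like solution* (PLS). A manifold of small PLS bifurcates from each simple eigenvalue of $H=D_m+V$. We ask which solutions converge to one of these manifolds, up to radiation.

Boussaid [B1] gave the first answer. For two simple eigenvalues $\lambda_0<\lambda_1$ with $\lambda_1-\lambda_0<m-|\lambda_0|$, he built a stable manifold for the first family of PLS. Its data lie in a weighted space $H^{s}_\sigma$ with $s>6$ and $\sigma>5/2$, and their component on the second eigenvector is determined by the other components. In [B2] he treated a resonant case with two double eigenvalues, in $H^s$ with $s>2$. Boussaid and Cuccagna [BCu] studied large PLS.

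The closest result to ours is due to Cuccagna and Tarulli [CT]. For nonlinearities of Soler type and several simple eigenvalues, they proved that all small $H^4$ solutions converge to a PLS up to radiation. The papers [B2], [BCu] and [CT] all assume a *nonlinear Fermi golden rule*: certain coefficients, which couple the discrete modes to the continuous spectrum, must not vanish.

This condition goes back to Sigal [Si], Buslaev and Perelman [BP] and Soffer and Weinstein [SW]. It also underlies the Schrödinger theory of Tsai and Yau [TY] and of Cuccagna and Maeda [CM1, CM2]. It is expected to be generic [GS], but the survey [CM3] records that such generic conditions had been proved only in very special situations. In [BaC] and [CM2], genericity is obtained by varying higher Taylor coefficients of the nonlinearity, under a further nonvanishing hypothesis. For a fixed cubic equation that freedom is absent. A coefficient of high order is then a long sum of nested resolvents with no visible sign.

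We prove that, **for every fixed $F$ with nonzero quartic part and an open and dense set of potentials, every small solution is asymptotically one PLS plus a dispersive wave**. No spectral hypothesis or golden rule is left in this statement. For quartic $F$, such as the Soler model, it holds in the whole subcritical range $H^s$, $s>1$. This range was known for $V=0$ [MNO].

To obtain genericity, we add to $V$ a well of width $\varepsilon$ and depth $\tau/\varepsilon$. At $\tau=1$ the rescaled well carries a zero mode of the massless Dirac operator. Just below this value it acts as a single anharmonic oscillator, and the golden rule coefficients can be computed in the limit $\varepsilon\to0$. They are not zero. Since they are analytic in $\tau$, they are also nonzero for small $\tau>0$. Zero modes were discovered by Loss and Yau [LY], and shrinking resonant wells are familiar from the theory of point interactions [AGHH]. To our knowledge this use of them is new. For the dynamics we adapt the refined profiles of Cuccagna and Maeda [CM2].

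Section 1 contains the statements. Section 2 proves a linear estimate and Section 3 constructs the profile. Sections 4 and 5 treat stabilization and stable directions. Section 6 proves genericity and does not depend on Sections 2–5. The appendix gives an exceptional potential.

## 1. Main results

### 1.1 Estimates for a Dirac operator with potential

We set $\|f\|_{H^s_\sigma}=\|\langle x\rangle^\sigma f\|_{H^s}$ and $L^2_\sigma=H^0_\sigma$. Scalar products are antilinear in the first variable. We write $R(\Omega)=(H-\Omega)^{-1}$ and $R_0(\Omega)=(D_m-\Omega)^{-1}$. For real $|\Omega|\ge m$ these denote limits from the upper half plane.

Let $\mathcal V$ be the class of potentials of [B1]: smooth Hermitian $V$ such that, for some $\rho>5$, $|\partial^aV|\le C_a\langle x\rangle^{-\rho-|a|}$ for all $a$. We give it the topology of the seminorms $\sup\langle x\rangle^{5+|a|}|\partial^aV|$. Compactly supported potentials are dense in $\mathcal V$.

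**Assumption 1.1.** The thresholds $\pm m$ are neither eigenvalues nor resonances of $H$. Equivalently, $1+R_0(\pm m)V$ is invertible on $L^2_{-2}$.

Let $\mathbf P_c$ be the projector on the continuous subspace $\mathcal H_c$ of $H$, and let $\mathbf P_d=1-\mathbf P_c$. Under Assumption 1.1 the following facts are known.

* **(L1)** [BG], [B1]. There are finitely many eigenvalues, all in $(-m,m)$, and the eigenfunctions are Schwartz functions. In the gap, the resolvent and the reduced resolvents are bounded on every $H^r_\sigma$. The map $\mathbb R\ni\Omega\mapsto R_0(\Omega)\in\mathcal B(L^2_2,H^1_{-2})$ is continuous, and $1+R_0(\Omega)V$ is invertible on $L^2_{-2}$ for $|\Omega|\ge m$.
* **(L2)** [B1, Theorem 1.1]. $\|e^{-itH}\mathbf P_c\|_{L^2_3\to L^2_{-3}}\lesssim\langle t\rangle^{-3/2}$.
* **(L3)** [B2, Theorem 1.1]. For every $s$, the following maps are bounded: $e^{-itH}\mathbf P_c$ from $H^s$ to $L^2_tH^s_{-2}$; $g\mapsto\int e^{itH}\mathbf P_cg\,dt$ from $L^2_tH^s_2$ to $H^s$; and $g\mapsto\int_{t'<t}e^{-i(t-t')H}\mathbf P_cg\,dt'$ from $L^2_tH^s_2$ to $L^2_tH^s_{-2}$.

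On the time interval $[0,T]$, put
$$\|\eta\|_{X_T}=\|\eta\|_{L^\infty H^s}+\|\eta\|_{L^2H^s_{-2}}+\|\eta\|_{L^2L^\infty}.$$

**Proposition 1.1 (Endpoint estimate).** *Suppose that Assumption 1.1 holds and $s>1$. If $i\partial_t\eta=H\eta+\mathbf P_c(f+g)$ and $\eta(0)\in\mathcal H_c$, then, uniformly in $T$,*
$$\|\eta\|_{X_T}\lesssim\|\eta(0)\|_{H^s}+\|f\|_{L^1H^s}+\|g\|_{L^2H^s_2}.$$

### 1.2 The PLS manifolds and the Fermi golden rule

**Assumption 1.2.** $F\in C^\infty(\mathbb C^4,\mathbb R)$, $F(e^{i\theta}\psi)=F(\psi)$ and $F(\psi)=O(|\psi|^4)$ at $0$.

We write $N=\nabla F$, and $F_4,F_6,\dots$ for the homogeneous Taylor terms of $F$. We call $s$ *admissible* if $s>3/2$, or if $s>1$ and $F=F_4$.

Suppose that the eigenvalues $\lambda_1<\dots<\lambda_n$ of $H$ are simple, with normalized eigenvectors $\phi_j$. Let $\mathcal K=\{k\in\mathbb Z^n:\sum k_j=1\}$, and let $\mathbf e_j$ be the basis vectors. For $k\in\mathbb Z^n$ and $z\in\mathbb C^n$, put
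$$|k|=\sum|k_j|,\qquad z^k=\prod_{k_j>0}z_j^{k_j}\prod_{k_j<0}\bar z_j^{\,-k_j}.$$
For $k,l\in\mathcal K$, write $l\prec k$ if $|l_j|\le|k_j|$ for all $j$ and $|l|<|k|$. Call $k$ *resonant* if $|k\cdot\lambda|>m$. Let $\mathcal B$ be the set of $k\in\mathcal K$ such that no $l\prec k$ is resonant. Split it into its resonant part $\mathcal R$ and the rest $\mathcal N$.

If $p\min_{j\ne j'}|\lambda_j-\lambda_{j'}|>2m$, all indices $\mathbf e_j+p(\mathbf e_j-\mathbf e_{j'})$ with $j\ne j'$ are resonant. Hence $\mathcal B$ is finite, with $|k|\le 2n(p+1)+1$ on $\mathcal B$. Moreover, for every pair $j\neq j'$ some element of $\mathcal R$ is supported in $\{j,j'\}$.

**Assumption 1.3.** The eigenvalues of $H$ are simple. The numbers $k\cdot\lambda$, $k\in\mathcal B$, are pairwise distinct and different from $\pm m$.

Following [CM2], set $\phi_{\mathbf e_j}=\phi_j$ and define by induction, for $k\in\mathcal B$ with $|k|\ge3$,
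$$G_k=[z^k]\,N\Big(\sum_{l\prec k}z^l\phi_l\Big),\qquad \phi_k=-R(k\cdot\lambda)G_k\quad\text{if }k\in\mathcal N.\tag{1.1}$$
Here $[z^k]$ is the coefficient of the monomial $z^k$ in the Taylor series in $(z,\bar z)$. All these functions are Schwartz functions.

**Assumption 1.4 (Fermi golden rule).** For every $k\in\mathcal R$,
$$\Gamma_k:=\pi^{-1}\operatorname{Im}\langle G_k,R(k\cdot\lambda)G_k\rangle>0.$$

Put $\zeta(z)=(\sum_{k\in\mathcal R}|z^k|^2)^{1/2}$.

**Proposition 1.2 (Refined profile).** *Suppose that Assumptions 1.1–1.3 hold, and let $r\ge2$ be an integer. Near $0\in\mathbb C^n$ there are smooth maps $\Phi$ into $H^r_4$ and $\omega$ into $\mathbb R^n$ such that $\Phi(e^{i\theta}z)=e^{i\theta}\Phi(z)$, $\omega$ depends only on the $|z_j|$, and*
$$\Phi(z)=\sum z_j\phi_j+O(|z|^3),\qquad\omega(z)=\lambda+O(|z|^2).$$
*With $X(z)=(-i\omega_j(z)z_j)_j$, they satisfy*
$$iD\Phi(z)X(z)=H\Phi(z)+N(\Phi(z))-\mathcal E(z),\qquad\Big\|\mathcal E(z)-\sum_{k\in\mathcal R}z^kG_k\Big\|_{H^r_4}\lesssim|z|^2\zeta(z).\tag{1.2}$$

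Since $\zeta$ vanishes on the coordinate axes, $S_j(v)=\Phi(v\mathbf e_j)$ is the profile of a PLS of frequency $E_j(v)=\omega_j(v\mathbf e_j)$. These are the $n$ PLS manifolds.

### 1.3 Stabilization and stable directions

Our main result is the combination of the next two theorems.

**Theorem 1.1 (Stabilization).** *Suppose that Assumptions 1.1–1.4 hold and that $s$ is admissible. There are $\epsilon_0,C>0$ such that, if $\|\psi_0\|_{H^s}\le\epsilon_0$, then:*

*(i) (NLDE) has a unique solution $\psi\in C(\mathbb R,H^s)\cap L^2_{\rm loc}(\mathbb R,L^\infty)$ with $\psi(0)=\psi_0$, and $\sup_t\|\psi(t)\|_{H^s}\le C\|\psi_0\|_{H^s}$.*

*(ii) There are an index $j$, a number $v_\infty\ge0$, a real function $\theta$ and $\xi_\infty\in\mathcal H_c\cap H^s$ such that*
$$\lim_{t\to+\infty}\big\|\psi(t)-e^{-i\theta(t)}S_j(v_\infty)-e^{-itH}\xi_\infty\big\|_{H^s}=0.$$
*If $v_\infty\neq0$, then $\dot\theta(t)\to E_j(v_\infty)$. If $H$ has no eigenvalue, the PLS term is absent.*

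**Theorem 1.2 (Genericity).** *Let $F$ satisfy Assumption 1.2 with $F_4\ne0$. The potentials which satisfy Assumptions 1.1, 1.3 and 1.4 form an open and dense subset of $\mathcal V$.*

We now return to the two eigenvalue setting of [B1]. Let $\{j,j'\}=\{1,2\}$, and let $p_\pm$ be the least positive integer $p$ with $|\lambda_j\pm p(\lambda_{j'}-\lambda_j)|>m$. The nonresonance condition of [B1] implies $p_-\ge2$. We put no restriction on $p_\pm$.

**Theorem 1.3 (Stable directions).** *Under the hypotheses of Theorem 1.1 with $n=2$, there are $\epsilon_1,c,C>0$ with the following property. Let $0<|v|\le\epsilon_1$, let $\xi\in\mathcal H_c$ satisfy $\|\xi\|_{H^s}\le c|v|$, and put*
$$\psi_0=S_j(v)+b\,\phi_{j'}+\xi,\qquad \delta(b)=\sup_{t\ge0}\inf_\theta\|\psi(t)-e^{i\theta}S_j(v)\|_{H^s}.$$

*(i) If $p_+\le p_-$, then $\delta(b)\le C(|b|+\|\xi\|_{H^s})$ for all $|b|\le c|v|$.*

*(ii) If $p_+>p_-$, there is $b=\Psi(v,\xi)$ with $|b|+\delta(b)\le C\|\xi\|_{H^s}$. On the other hand, $\delta(b)>c|v|$ whenever $C\|\xi\|_{H^s}<|b|\le c|v|$.*

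*In case (i), and for $b=\Psi(v,\xi)$ in case (ii), the limiting PLS lies on the $j$-th manifold, and $|v_\infty-|v||\le C\delta(b)$.*

Thus in case (i) all directions are stable, including that of the other eigenvector.

The word "generic" cannot be dropped from the main result.

**Proposition 1.3.** *For $F=\frac14(\psi^*\beta\psi)^2$ there is $V\in C_c^\infty$ with arbitrarily small solutions that are not asymptotic to a PLS plus a dispersive wave.*

**Remark.** The result has three limitations. Theorem 1.2 does not cover $F_4=0$. We do not reach $s=1$, which is known for the Soler model when $V=0$ [BH]. Finally, for its smooth localized data, [B1] also covers exceptional potentials, needs no relation between $\xi$ and $v$, and gives decay rates and a Lipschitz map $\Psi$ with a quadratic bound. We do not claim these refinements.

## 2. Proof of Proposition 1.1: the endpoint estimate

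The first two norms in $X_T$ are controlled by (L3), Minkowski's inequality and the uniform boundedness of $e^{-itH}$ on $H^s$. Since $\|V\eta\|_{H^s_2}\lesssim\|\eta\|_{H^s_{-2}}$, we can move $V\eta$ into $g$. It therefore suffices to bound the $L^2L^\infty$ norm when $V=0$.

Let $\Delta_j$, $j\ge0$, be Littlewood–Paley projectors, and fix $\theta\in(0,1]$ with $s>1+\theta/2$. The free dispersive estimate ([Br], [B1, Theorem 3.1]) reads
$$\|e^{-itD_m}\Delta_j\|_{L^1\to L^\infty}\lesssim2^{(2+\theta)j}\,\mathsf k(t),\qquad\mathsf k(t)=\min(|t|^{-1+\theta/2},|t|^{-1-\theta/2}).\tag{2.1}$$
As $\mathsf k\in L^1$, the $TT^*$ argument and Young's inequality give
$$\|e^{-itD_m}\Delta_j\|_{L^2\to L^2L^\infty}\lesssim2^{(1+\theta/2)j}.\tag{2.2}$$
Summation in $j$ handles $\eta(0)$ and $f$.

For $g$ we use a Whitney decomposition, as in [KT]. Up to a null set, $\{t'<t\}$ is a disjoint union of dyadic squares $J\times J'$ of side $2^l$, $l\in\mathbb Z$, on which $2^l\le t-t'\le2^{l+2}$. Each interval occurs in a bounded number of squares.

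By (2.2) and the second estimate in (L3), the squares of one size contribute at most $C2^{(1+\theta/2)j}\|\Delta_jg\|_{L^2L^2_2}$ to the $L^2L^\infty$ norm of the Duhamel integral of $\Delta_jg$. We use this bound for $|l|\le6j/\theta$. Over the remaining values of $t-t'$, the integral of $\mathsf k$ is $O(2^{-3j})$. By (2.1), Young's inequality and $L^2_2\subset L^1$, all the remaining squares together contribute at most $C\|\Delta_jg\|_{L^2L^2_2}$.

Finally, $\|\Delta_jg\|_{L^2_2}\lesssim2^{-sj}\|g\|_{H^s_2}$, and $\sum(1+j)2^{(1+\theta/2-s)j}$ converges. ∎

## 3. Proof of Proposition 1.2: the refined profile

### 3.1 A division property

For $\theta\in\mathbb T^n$, let $e^{i\theta}z=(e^{i\theta_j}z_j)_j$. A smooth function $f$ on a ball of $\mathbb C^n$ has *type* $k$ if $f(e^{i\theta}z)=e^{ik\cdot\theta}f(z)$. In that case $(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})f=k_jf$. If $k_j\geq1$, differentiation of $\varrho^{k_j}f(\dots,\varrho z_j,\dots)$ in $\varrho$ gives
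$$f(z)=z_j\int_0^12\varrho^{k_j}(\partial_{z_j}f)(\dots,\varrho z_j,\dots)\,d\varrho.$$
The integral has type $k-\mathbf e_j$. There is a conjugate formula when $k_j\le-1$.

By iteration, if each $l_j$ lies between $0$ and $k_j$, then
$$f=z^l\tilde f,\qquad\|\tilde f\|_{C^p}\le C_{p,l}\|f\|_{C^{p+|l|}}.\tag{3.1}$$
If $l=k$, then $\tilde f$ has type $0$, so $\tilde f=\tilde f(0)+O(|z|^2)$.

### 3.2 Construction of the profile

For $U=(U_k)_{k\in\mathcal N}$ with $U_k\in H^r_4$, set $U(\theta)=\sum e^{ik\cdot\theta}U_k$. Let $N_k(U)$ be the Fourier coefficients of $N(U(\theta))$. By gauge invariance they vanish unless $k\in\mathcal K$. We want to solve
$$(H-k\cdot\omega)U_k+N_k(U)=0\quad(k\in\mathcal N),\qquad\langle\phi_j,U_{\mathbf e_j}\rangle=z_j.\tag{3.2}$$

First omit, for each $j$, the $\phi_j$ component of the equation with $k=\mathbf e_j$. By Assumption 1.3, (L1) and the implicit function theorem, the other equations have a unique small solution $U(z,\omega)$, smooth near $(0,\lambda)$. By uniqueness, $U_k$ has type $k$ in $z$. By (3.1), $\langle\phi_j,N_{\mathbf e_j}(U)\rangle=z_jh_j(z,\omega)$, where $h_j$ is smooth, of type $0$ and $O(|z|^2)$.

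We claim that $h_j$ is real. The mean of $\partial_{\theta_j}\int F(U(\theta))\,dx$ over $\mathbb T^n$ vanishes, so
$$\sum_{k\in\mathcal N}k_j\operatorname{Im}\langle U_k,N_k(U)\rangle=0.$$
Since $H$ is self-adjoint and $\omega$ is real, the equations already solved show that $\operatorname{Im}\langle U_k,N_k\rangle$ equals $|z_{j'}|^2\operatorname{Im}h_{j'}$ for $k=\mathbf e_{j'}$, and vanishes for the other $k$. Hence $|z_j|^2\operatorname{Im}h_j=0$, which proves the claim.

The omitted equations follow from $\omega_j=\lambda_j+h_j(z,\omega)$, which we solve for $\omega(z)$ by the implicit function theorem. Put $\Phi(z)=\sum_{k\in\mathcal N}U_k(z,\omega(z))$. Then $iD\Phi\,X=\sum(k\cdot\omega)U_k$. So the identity in (1.2) holds with $\mathcal E=\sum_{k\notin\mathcal N}N_k$, where $N_k$ is the component of type $k$ of $N(\Phi(z))$.

By (3.1), $U_l=z^l\tilde U_l$, and all nonconstant Taylor monomials of $\tilde U_l$ contain a factor $|z_j|^2$. No monomial $z^k$ contains such a factor. Induction in (3.2) thus gives $\tilde U_l(0)=\phi_l$, and then $N_k=z^k(G_k+O(|z|^2))$ for $k\in\mathcal R$.

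If $k\in\mathcal K\setminus\mathcal B$, there is $l\in\mathcal R$ with $l\prec k$, and $|k|\geq|l|+2$ by parity. Every $C^p$ norm of $N_k$ decays rapidly in $k$. Hence (3.1) gives $\|N_k\|_{H^r_4}\lesssim\langle k\rangle^{-n-1}|z^l||z|^2$. Summation proves (1.2). ∎

## 4. Proof of Theorem 1.1: stabilization towards the PLS manifolds

We use the product estimate $\|fg\|_{H^s}\lesssim\|f\|_\infty\|g\|_{H^s}+\|f\|_{H^s}\|g\|_\infty$ and, when $s>3/2$, Moser's composition estimate. With Proposition 1.1, a contraction in $CH^s\cap L^2L^\infty$ solves (NLDE) on a unit time interval for small data, with continuous dependence. Uniqueness follows from Gronwall's lemma in $L^2$. Since $H^1\subset L^6$, the solution belongs to $C^1L^2$. The charge $\|\psi\|_2^2$ and the energy $\langle\psi,H\psi\rangle+2\int F(\psi)$ are conserved.

### 4.1 Step 1: Decomposition of the system

Take $r\ge s+2$ in Proposition 1.2. The map $z\mapsto\mathbf P_d\Phi(z)$ is a local diffeomorphism. So every small $\psi$ can be written uniquely as
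$$\psi=\Phi(z)+\eta,\qquad\eta\in\mathcal H_c,$$
with $|z|+\|\eta\|\simeq\|\psi\|$ both in $L^2$ and in $H^s$. Put $Y=\dot z-X(z)$. By (1.2),
$$i\partial_t\eta+iD\Phi(z)Y=H\eta+\mathcal E(z)+N(\eta)+N_\times,\tag{4.1}$$
where
$$N_\times=N(\Phi+\eta)-N(\Phi)-N(\eta)=\int_0^1\!\!\int_0^1D^2N(a\Phi+a'\eta)(\Phi,\eta)\,da\,da'.$$

Suppose that $|z|\le\epsilon$ on $[0,T]$ and $\|\eta\|_{X_T}\le\epsilon$, with $\epsilon$ small. Let $y=\|\eta\|_{H^s_{-2}}+\|\eta\|_\infty$ and $Z_T=\|\zeta(z)\|_{L^2(0,T)}$.

The function $D^2N(u)$ is bounded by $C\|u\|$ both in $H^s$ and in $L^\infty$. Indeed $D^2N$ is linear if $F=F_4$, and otherwise $s>3/2$. Therefore
$$\|N_\times\|_{H^s_2}\lesssim(\epsilon+\|\eta\|_\infty)\,\epsilon\|\eta\|_{H^s_{-2}}+\epsilon^2\|\eta\|_\infty\lesssim\epsilon^2y.$$
Also $\|N(\eta)\|_{L^1H^s}\lesssim\epsilon^2\|\eta\|_{X_T}$ and $\|N(\eta)\|_{L^1_x}\lesssim\epsilon^2y$.

Applying $\mathbf P_d$ to (4.1) gives $|Y|\lesssim\zeta+\epsilon^2y$. Since $\mathbf P_cD\Phi=O(|z|^2)$, applying $\mathbf P_c$ gives
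$$i\partial_t\eta=H\eta+\mathbf P_c\Big(\sum_{k\in\mathcal R}z^kG_k+N(\eta)+g\Big),\qquad\|g\|_{H^s_2}\lesssim\epsilon^2(\zeta+y).\tag{4.2}$$
Define
$$\eta_1=-i\sum_{k\in\mathcal R}\int_0^Te^{-i(T-t)H}z(t)^k\,\mathbf P_cG_k\,dt.$$
Proposition 1.1 yields
$$\|\eta\|_{X_T}\lesssim\|\eta(0)\|_{H^s}+Z_T,\qquad\|\eta(T)-\eta_1\|_{H^s}\lesssim\|\eta(0)\|_{H^s}+\epsilon^2Z_T.\tag{4.3}$$

Put $c_k=z^k$ and $\Omega_k=k\cdot\lambda$. As $|k|\ge3$ on $\mathcal R$, we have $|\dot c_k+i\Omega_kc_k|\lesssim\epsilon^2(\zeta+|Y|)$. Thus
$$\Lambda_T:=\sum_{k\in\mathcal R}\big(\|c_k\|_{L^\infty}+\|\dot c_k+i\Omega_kc_k\|_{L^2}\big)\lesssim\sup_{[0,T]}\zeta+\epsilon^2\big(\|\eta(0)\|_{H^s}+Z_T\big).\tag{4.4}$$

### 4.2 Step 2: The charge and energy of the radiation

**Lemma 4.1.** *Let $\mathsf p$ be a real affine function. For every $\kappa>0$ there is $C_\kappa$, independent of $T$ and of the solution, such that*
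$$\Big|\langle\eta_1,\mathsf p(H)\eta_1\rangle-2\pi\sum_{k\in\mathcal R}\mathsf p(\Omega_k)\Gamma_k\|c_k\|_{L^2(0,T)}^2\Big|\le\kappa Z_T^2+C_\kappa\Lambda_T^2.$$

*Proof.* Let $\hat c_k(\Omega)=\int_0^Te^{i\Omega t}c_k\,dt$, so that $\|\hat c_k\|_2^2=2\pi\|c_k\|_2^2$. By (L2), the spectral measure of the pair $(\mathbf P_cG_k,\mathbf P_cG_l)$ has a bounded continuous density $\varrho_{kl}$. The same holds for $\mathsf p\varrho_{kl}$, because $\mathsf p(H)G_l$ is a Schwartz function. We have $\varrho_{kk}(\Omega_k)=\Gamma_k$ and
$$\langle\eta_1,\mathsf p(H)\eta_1\rangle=\sum_{k,l}\int\overline{\hat c_k}\,\hat c_l\,\mathsf p\,\varrho_{kl}\,d\Omega.$$
Choose disjoint intervals $I_k$ centered at the $\Omega_k$, so short that $\mathsf p\varrho_{kk}$ oscillates by at most $\kappa/20$ on $I_k$. Integration by parts gives
$$i(\Omega-\Omega_k)\hat c_k=\big[e^{i\Omega t}c_k\big]_0^T-\int_0^Te^{i\Omega t}(\dot c_k+i\Omega_kc_k)\,dt.$$
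Hence $\|\hat c_k\|_{L^2(\mathbb R\setminus I_k)}\le C_\kappa\Lambda_T$. Replacing each $\hat c_k$ by its restriction to $I_k$ therefore costs at most $C_\kappa(\Lambda_TZ_T+\Lambda_T^2)$, and it removes the terms with $k\ne l$. The lemma follows. ∎

Take $\mathsf p=1$ and use Assumption 1.4, (4.3) and (4.4). For small $\epsilon$ we obtain
$$Z_T\lesssim\|\eta(T)\|_2+\|\eta(0)\|_{H^s}+\sup_{[0,T]}\zeta.\tag{4.5}$$

### 4.3 Step 3: End of the proof

Conservation of charge gives $|z|+\|\eta\|_2\lesssim\|\psi_0\|_2$. So (4.3) and (4.5) imply
$$\|\eta\|_{X_T}+Z_T\le C_0\|\psi_0\|_{H^s},\tag{4.6}$$
where $C_0$ does not depend on $\epsilon$ or $T$. Choose $\epsilon=C_1\|\psi_0\|_{H^s}$ with $C_1>C_0$ large, and then $\epsilon_0$ small. A continuity argument proves (4.6) for all $T$. Negative times are treated in the same way. This proves (i).

The source term in (4.2) now belongs to $L^1H^s+L^2H^s_2$. By (L3), $e^{itH}\eta(t)$ converges in $H^s$ to some $\xi_\infty\in\mathcal H_c$. In particular $\eta(t)\rightharpoonup0$.

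Each $c_k$ belongs to $H^1(0,\infty)$, so it tends to $0$. Since every pair of indices supports an element of $\mathcal R$, we get $z_jz_{j'}\to0$ for $j\ne j'$. Moreover $\langle\Phi(z),\eta\rangle\to0$, so
$$\|\Phi(z(t))\|_2^2\longrightarrow\|\psi_0\|_2^2-\|\xi_\infty\|_2^2.$$

The function $v\mapsto\|S_j(v)\|_2$ is strictly increasing for small $v\geq0$. The limit set of $z(t)$ is thus either $\{0\}$, or contained in a union of $n$ disjoint circles, one on each axis. Being connected, it lies in a single circle $\{e^{i\theta}v_\infty\mathbf e_j\}$. This gives the expansion in (ii), with $\theta=-\arg z_j$ when $v_\infty\ne0$.

Finally, $\eta(t)$ is bounded in $L^3$ and tends to $0$ in $L^3_{\rm loc}$. By (4.1), $Y\to0$. If $v_\infty\neq0$, this gives $\dot\theta\to E_j(v_\infty)$. ∎

## 5. Proof of Theorem 1.3: stable directions

Let $a=|v|$ and write $\|\xi\|$ for the $H^s$ norm. By (4.6), Section 4 applies with $\epsilon\simeq a$. Put
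$$d=|z_{j'}|+\big||z_j|-a\big|+\|\eta\|_{H^s},\qquad D_T=\sup_{[0,T]}d.$$
The quantity $d$ is comparable to the $H^s$ distance from $\psi$ to the circle $\{e^{i\theta}S_j(v)\}$. Initially,
$$z(0)=v\mathbf e_j+b\mathbf e_{j'}+O(a^2|b|),\qquad\eta(0)=\xi+O(a^2|b|),$$
so $d(0)\simeq|b|+\|\xi\|$.

### 5.1 Step 1: A balance law

Suppose that $D_T\le\kappa a$. Below, $o(1)$ denotes a quantity that is arbitrarily small when $\kappa$ and $\epsilon_1$ are small.

We have $\zeta\lesssim a^2d$. By (4.3)–(4.5),
$$Z_T\lesssim D_T,\qquad\Lambda_T\lesssim a^2D_T,\qquad\|\eta(T)-\eta_1\|_{H^s}\lesssim\|\xi\|+a^2D_T.$$
Let $S=S_j(ae^{i\vartheta})$ with $\vartheta=\arg z_j$. Then
$$\psi-S=(|z_j|-a)e^{i\vartheta}\phi_j+z_{j'}\phi_{j'}+\eta+O(a^2d).$$
It follows that $\|\psi\|_2^2-\|S\|_2^2=2a(|z_j|-a)+O(a^3d+d^2)$. The left side is constant in time, so $||z_j|-a|\le o(1)D_T$ on $[0,T]$. With (4.3), this gives
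$$D_T\lesssim\|\xi\|+\sup_{[0,T]}|z_{j'}|+Z_T.\tag{5.1}$$

The functional $\mathcal S(\psi)=\langle\psi,(H-E_j(a))\psi\rangle+2\int F(\psi)$ is conserved, and $S$ is a critical point of it. Taylor's formula gives
$$\mathcal S(\psi)-\mathcal S(S)=(\lambda_{j'}-\lambda_j)|z_{j'}|^2+\langle\eta,(H-\lambda_j)\eta\rangle+O(a^2d^2).$$
Apply Lemma 4.1 with $\mathsf p(\Omega)=\Omega-\lambda_j$, and note that $\Omega_k-\lambda_j=k_{j'}(\lambda_{j'}-\lambda_j)$. For $t\le T$ we obtain
$$|z_{j'}(t)|^2-|z_{j'}(0)|^2+2\pi\sum_{k\in\mathcal R}k_{j'}\Gamma_k\|z^k\|^2_{L^2(0,t)}=O(\|\xi\|D_T)+o(1)D_T^2.\tag{5.2}$$

The only possible elements of $\mathcal R$ are $k^\pm=\mathbf e_j\pm p_\pm(\mathbf e_{j'}-\mathbf e_j)$. They satisfy
$$|z^{k^+}|=|z_j|^{p_+-1}|z_{j'}|^{p_+},\qquad|z^{k^-}|=|z_j|^{p_-+1}|z_{j'}|^{p_-}.$$
If $p_+\le p_-$, then $\mathcal R=\{k^+\}$. If $p_+\ge p_-+2$, then $\mathcal R=\{k^-\}$. If $p_+=p_-+1$, both occur, but $|z^{k^+}|\le2\kappa|z^{k^-}|$. Thus the sum in (5.2) is comparable to $Z_t^2$ in case (i), and to $-Z_t^2$ in case (ii).

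### 5.2 Step 2: Conclusion

In case (i), (5.1) and (5.2) give $D_T\lesssim|b|+\|\xi\|$. If $c$ is small, a continuity argument extends this to all $T$.

In case (ii), use (5.2) first at $t=T$, to bound $|z_{j'}(0)|$ and $Z_T$. Then use it at a general $t$, to bound $\sup|z_{j'}|$. With (5.1), we get
$$D_T\le\kappa a\quad\Longrightarrow\quad D_T\lesssim|z_{j'}(T)|+\|\xi\|.\tag{5.3}$$

Consider $\mathcal O=\{(T,b):D_T<\kappa a\}$, which is relatively open in $[0,\infty)\times\mathbb C$ and bounded in $b$. If $c$ is small, (5.3) shows that the continuous map $(T,b)\mapsto z_{j'}(T)$ has no zero on the relative boundary of $\mathcal O$. At $T=0$ the map is $b+O(a^2|b|)$, which has Brouwer degree $1$. By homotopy invariance it has a zero $b_T$ in $\mathcal O$ for every $T$, and (5.3) gives $D_T\lesssim\|\xi\|$ for this datum. Any limit point $\Psi$ of $b_T$, as $T\to\infty$, satisfies $|\Psi|+\delta(\Psi)\lesssim\|\xi\|$.

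Whenever $D_\infty\le\kappa a$, the limit circle in Theorem 1.1 must lie on the $j$-th axis, and $|v_\infty-a|\le D_\infty$. In particular $z_{j'}(T)\to0$. In case (ii), (5.3) then forces $|b|\lesssim\|\xi\|$. This proves the instability statement. ∎

## 6. Proof of Theorem 1.2: genericity of the Fermi golden rule

We use unique continuation in the following form: a solution of a stationary Dirac equation with smooth potential which vanishes on an open set vanishes everywhere.

### 6.1 Step 1: Openness and first reductions

The operator $1+R_0(\Omega)V$ depends continuously on $(\Omega,V)$. Hence Assumption 1.1 is an open condition, and eigenvalues stay away from $\pm m$ locally uniformly in $V$. Their number, with multiplicity, is locally constant, and they vary continuously.

Under Assumption 1.3, the frequencies indexed by $\mathcal N$ stay in the open gap and those indexed by $\mathcal R$ stay outside its closure. So $\mathcal N$ and $\mathcal R$ are locally constant, and Assumption 1.3 is open. With a continuous choice of the $\phi_j$, the $G_k$ vary continuously in $H^2_2$. By (L1), the $\Gamma_k$ are continuous. This proves openness.

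For density, we may start from $V\in C_c^\infty$. By the analytic Fredholm theorem, $\tau V$ satisfies Assumption 1.1 for all $\tau$ outside a discrete set.

Let $\phi,\phi'$ be orthonormal eigenvectors with the same eigenvalue. Suppose that every Hermitian $W\in C_c^\infty$ had a scalar compression to the eigenspace. Then $\phi'\phi^*=0$ and $|\phi|=|\phi'|$ pointwise, which is impossible. So first order perturbation theory splits the eigenvalue. After finitely many small perturbations, all eigenvalues are simple.

We may thus assume that $V$ is *regular*, meaning compactly supported, with simple eigenvalues, and satisfying Assumption 1.1.

### 6.2 Step 2: Construction of a zero mode

Let $B$ be the open unit ball, and let $A=(\alpha\cdot P)^{-1}$, with kernel $A(x)=i\alpha\cdot x/(4\pi|x|^3)$. For a smooth $W\ge0$ supported in $\overline B$, put $w=W^{1/2}$ and $K=wAw$. This operator is compact and self-adjoint on $L^2(B)$. If $Kh=-h$, then $\chi=-Awh$ satisfies
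$$w\chi=h,\qquad(\alpha\cdot P+W)\chi=0,\qquad|\chi(x)|\lesssim\langle x\rangle^{-2}.$$
We set $g=\int W\chi\,dx\in\mathbb C^4$.

**Lemma 6.1.** *Suppose that $F_4\ne0$, and let a finite set of nonzero vectors $u\in\mathbb C^4$ be given. There is $W$ as above such that $-1$ is the lowest eigenvalue of $K$ and is simple, $g^*u\neq0$ for each given $u$, and $\int F_4(\chi)\,dx\ne0$.*

*Proof.* Start with a scalar $W$ which is positive in $B$. We only perturb it by small Hermitian elements of $C_c^\infty(B)$, and multiply it by positive constants. The form of $A$ takes negative values on $C_c^\infty(B)$, so we can normalize the lowest eigenvalue to be $-1$. Each required property persists under small perturbations. It suffices to obtain them one at a time.

*Simplicity.* Along $W+\tau\dot W$, the derivative of $K$ on the eigenspace is
$$\langle h',\dot Kh\rangle=-\langle\chi',\dot W\chi\rangle.$$
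As in Step 1, this form is not always scalar if the multiplicity exceeds one. So we can make the lowest eigenvalue simple.

*The condition $g^*u\ne0$.* Suppose that $g^*u=\langle h,wu\rangle=0$. By the Fredholm alternative there is $\psi$ with $\psi+AW\psi=u$. Take any $\dot W$ with $\langle\chi,\dot W\chi\rangle=0$. The normalizing constant is then stationary. Differentiating $f=-WAf$, where $f=W\chi$, gives $\dot f+WA\dot f=\dot W\chi$. Hence
$$u^*\dot g=\langle\psi+AW\psi,\dot f\rangle=\langle\psi,\dot W\chi\rangle.$$
If this vanished for all such $\dot W$, there would be a constant $c$ with $\langle\psi-c\chi,\dot W\chi\rangle=0$ for every $\dot W$. By unique continuation $\chi\ne0$ on a dense set, so $\psi=c\chi$ in $B$. Then $u=c(\chi+AW\chi)=0$ in $B$, a contradiction. Thus a small perturbation gives $g^*u\neq0$.

*The quartic integral.* Let $J(\psi)=(\psi^*\alpha_a\psi)_{a=1,2,3}$. Then $\operatorname{div}J(\chi)=0$. Fix a small ball $B'$, with closure in $B$ and center $x_0$, on whose closure $\chi\ne0$.

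Let $\tilde\chi-\chi\in C_c^\infty(B')$ be small, with $\operatorname{div}J(\tilde\chi)=0$. The function $q=-(\alpha\cdot P+W)\tilde\chi$ is supported in $B'$, and $\tilde\chi^*q$ is real by the divergence condition. Therefore $\tilde\chi$ is a zero mode for the small Hermitian perturbation
$$\tilde W=W+\frac{q\tilde\chi^*+\tilde\chi q^*}{|\tilde\chi|^2}-\frac{(\tilde\chi^*q)\,\tilde\chi\tilde\chi^*}{|\tilde\chi|^4}.$$
Its eigenvalue $-1$ is still simple and lowest. It remains to show that $\int F_4(\tilde\chi)$ cannot vanish for all such $\tilde\chi$. Suppose that it does.

The vectors $\alpha_a\psi$ are nonzero and orthogonal for the real scalar product when $\psi\ne0$. So $J$ is a submersion there, and we can use coordinates $(J,\sigma)\in\mathbb R^3\times\mathbb R^5$ near $\chi(x_0)$. Shrinking $B'$, we may vary $\sigma(x)$ freely and add to $J(x)$ any small divergence free field supported in $B'$. The values $\tilde\chi(x_0)$ then fill a neighborhood of $\chi(x_0)$.

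The first variation in $\sigma$ shows that $F_4=\mathsf f(J)$ on this neighborhood, for a smooth function $\mathsf f$. The second variation in $J$ gives
$$\int\mathsf f''(J(\tilde\chi))(J',J')\,dx=0$$
for every divergence free $J'$ supported near $x_0$. Take $J'=L^{-1}\operatorname{curl}(\varphi(x)\cos(Lp\cdot x)\,p')$, with a cutoff $\varphi$ and $p,p'\in\mathbb R^3$, and let $L\to\infty$. Since $\varphi$ and $p\times p'$ are arbitrary, $\mathsf f''=0$. So the quartic form $F_4$ agrees on an open set with a polynomial of degree at most two. This forces $F_4=0$, a contradiction. ∎

From now on $\|h\|_2=1$.

### 6.3 Step 3: A shrinking well

Let $V$ be regular. Choose a point outside $\operatorname{supp}V$ and take it as the origin. With $W$ as in Lemma 6.1, put
$$W_\varepsilon(x)=\varepsilon^{-1}W(x/\varepsilon),\qquad V_\tau=V+\tau W_\varepsilon.$$
We let $\mathsf R(\Omega)$ denote one of the following operators associated with $H=D_m+V$:

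* (a) $R(\Omega)$, for real $\Omega$ near a point of the gap which is not an eigenvalue;
* (b) $R(\Omega)(1-\Pi_j)$, where $\Pi_j$ projects on $\phi_j$, for $\Omega$ in a small complex disc around $\lambda_j$;
* (c) $R(\Omega)$, for real $\Omega$ near a point outside $[-m,m]$.

Only finitely many such neighborhoods will occur, and all bounds are uniform on them.

The kernel of $R_0(\Omega)$ is $(D_m+\Omega)e^{-\kappa|x|}/(4\pi|x|)$, with $\kappa^2=m^2-\Omega^2$. It equals
$$A(x)+\frac{m\beta+\Omega}{4\pi|x|}+O(1)$$
on all of $\mathbb R^3$. We have $\mathsf R=R_0-\mathsf RVR_0$, with an additional term $-\Pi_jR_0$ in case (b). For $x'$ near $0$, the functions $VR_0(\cdot,x')$ are bounded in $C_c^\infty$. Hence the kernel of $\mathsf R-R_0$ is bounded for such $x'$ and all $x$. In cases (a) and (b) it also decays rapidly in $x$.

Write $\tilde f(x)=f(\varepsilon x)$, and let $\tilde{\mathsf R}$ have kernel $\varepsilon^2\mathsf R(\varepsilon x,\varepsilon x')$. Then $\widetilde{\mathsf Rf}=\varepsilon\tilde{\mathsf R}\tilde f$. For $|x'|\le1$ and all $x$,
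$$\tilde{\mathsf R}(x,x')=A(x-x')+\varepsilon\frac{m\beta+\Omega}{4\pi|x-x'|}+O(\varepsilon^2),\tag{6.1}$$
$$|\tilde{\mathsf R}(x,x')|\lesssim|x-x'|^{-2}\quad\text{in cases (a) and (b)}.\tag{6.2}$$

In case (a), self-adjointness gives the same estimates for $|x|\le1$ and all $x'$. Also in case (a), $\mathsf R$ maps $L^2$ to $H^1\subset L^3\cap L^6$. It maps $L^6$ to $L^\infty$, because $\mathsf R=R_0-R_0VR_0+R_0V\mathsf RVR_0$ and the kernel of $R_0$ lies in $L^{6/5}$. By scaling,
$$\|\varepsilon\tilde{\mathsf R}f\|_{L^3\cap L^\infty}\lesssim\varepsilon^{1/2}\|f\|_{L^1\cap L^\infty}\quad\text{in case (a)}.\tag{6.3}$$

**Lemma 6.2.** *There is $\mu_0$ such that, for small $\varepsilon$ and $0\le\tau\le1-\mu_0\varepsilon$, the operator*
$$M_\varepsilon=\varepsilon\tau(1+\tau w\tilde{\mathsf R}w)^{-1}$$
*exists and is uniformly bounded on $L^\infty(B)$. Fix $\mu\geq\mu_0$. If $\tau=1-\mu\varepsilon$ and the spectral parameter tends to $\Omega$ as $\varepsilon\to0$, then in norm*
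$$M_\varepsilon\to\frac{h\langle h,\cdot\rangle}{d(\Omega)},\qquad d(\Omega)=\nu+\|\chi\|_2^2\,\Omega,\qquad\nu=\mu+m\langle wh,\beta(-\Delta)^{-1}wh\rangle\in\mathbb R.$$

*Proof.* The operator $K$ is compact on $L^\infty(B)$, with the same nonzero eigenvalues as on $L^2(B)$. With $\Pi=h\langle h,\cdot\rangle$, Lemma 6.1 gives
$$(1+\tau K)^{-1}=\frac{\Pi}{1-\tau}+O(1)\quad\text{for }0\le\tau<1.$$
By (6.1), $w\tilde{\mathsf R}w=K+\varepsilon K'+O(\varepsilon^2)$, where $K'=w(m\beta+\Omega)(-\Delta)^{-1}w$. A Neumann series proves the first assertion.

For $\tau=1-\mu\varepsilon$ we have $\varepsilon(1+\tau K)^{-1}\to\Pi/\mu$. Hence
$$M_\varepsilon\to(1+\Pi K'/\mu)^{-1}\Pi/\mu=\frac{\Pi}{\mu+\langle h,K'h\rangle}.$$
Finally, $\langle wh,(-\Delta)^{-1}wh\rangle=\|\chi\|_2^2$. ∎

Consequently, for locally bounded $\psi^0$, the equation $\psi=\psi^0-\tau\mathsf RW_\varepsilon\psi$ has a unique solution, given by
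$$\tilde\psi=\tilde\psi^0-\varepsilon^{-1}\tilde{\mathsf R}wM_\varepsilon w\tilde\psi^0.\tag{6.4}$$
In cases (a) and (c), it follows that $1+R_0(\Omega)V_\tau$ is invertible. By (6.1), $\tilde{\mathsf R}w\to Aw$ as operators into $L^\infty(\mathbb R^3)$. By (6.2), these operators are uniformly bounded into $L^3$ in cases (a) and (b).

### 6.4 Step 4: The eigenvalues

Take case (b) with $\psi^0=\phi_j$. Then $\langle\phi_j,\psi\rangle=1$, and
$$(D_m+V_\tau-\Omega)\psi=\big(\lambda_j-\Omega+\langle\phi_j,\tau W_\varepsilon\psi\rangle\big)\phi_j.$$
So $\psi$ is an eigenvector when
$$\Omega=\lambda_j+\varepsilon\langle w\tilde\phi_j,M_\varepsilon w\tilde\phi_j\rangle.$$
By Rouché's theorem this equation has exactly one root $\lambda_j(\tau)=\lambda_j+O(\varepsilon)$ in the disc. The root is simple, hence analytic in $\tau\in[0,1-\mu_0\varepsilon]$. It is real because it is an eigenvalue. Denote the eigenvector by $\phi_j(\tau)$. For small $\tau$ these are all the eigenvalues of $D_m+V_\tau$. Other eigenvalues may appear for larger $\tau$, but they play no role.

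At $\tau=1-\mu\varepsilon$, Lemma 6.2 and (6.4) give, as $\varepsilon\to0$,
$$\lambda_j(\tau)=\lambda_j+\varepsilon\frac{|g^*\phi_j(0)|^2}{d(\lambda_j)}+o(\varepsilon),\qquad\varepsilon\widetilde{\phi_j(\tau)}\to c_j\chi\ \text{ in }L^\infty,\qquad c_j=\frac{g^*\phi_j(0)}{d(\lambda_j)}.\tag{6.5}$$
Moreover $\varepsilon\widetilde{\phi_j(\tau)}$ is bounded in $L^3$, since $\|\varepsilon\tilde\phi_j\|_3=\|\phi_j\|_3$.

**Lemma 6.3.** *Let $V$ be regular, $x_0\notin\operatorname{supp}V$, and let $p$ be a nonzero polynomial on $\mathbb R^n$. There are arbitrarily small perturbations of $V$ in $C_c^\infty(\mathbb R^3\setminus\{x_0\})$ for which $p(\lambda)\neq0$.*

*Proof.* We argue by induction on the degree, the constant case being trivial. By the induction hypothesis we may assume that $\nabla p(\lambda)\ne0$. We may also assume that $p(\lambda)=0$.

Place the origin outside $\operatorname{supp}V\cup\{x_0\}$, at a point where no $\phi_j$ vanishes. This is possible by unique continuation. Choose $W$ with $g^*\phi_j(0)\ne0$ for all $j$. By (6.5),
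$$\varepsilon^{-1}p(\lambda(1-\mu\varepsilon))\to\sum_j\partial_jp(\lambda)\frac{|g^*\phi_j(0)|^2}{\nu+\|\chi\|_2^2\lambda_j}.$$
The poles are distinct, so the right side is a nonzero rational function of $\mu$. For suitable $\mu$ and $\varepsilon$, the analytic function $\tau\mapsto p(\lambda(\tau))$ is therefore not identically zero. It is then nonzero for all small $\tau>0$. ∎

The set $\mathcal B$ is contained in a fixed finite subset of $\mathcal K$, locally uniformly in $V$. Apply Lemma 6.3 to the product of the factors $(k-l)\cdot\lambda$, $k\neq l$, and $k\cdot\lambda\pm m$ over that subset. This proves that Assumption 1.3 holds on a dense set.

### 6.5 Step 5: The golden rule coefficients

Let $V$ be regular and satisfy Assumption 1.3, and fix $k\in\mathcal R$. By openness, it suffices to obtain $\Gamma_k>0$ for this one index by a small compactly supported perturbation.

*A scalar criterion.* For $\Omega$ near $k\cdot\lambda$, let
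$$u_0(x)=e^{i\varkappa x_1}(\varkappa\alpha_1+m\beta+\Omega)u_*,\qquad\varkappa=\sqrt{\Omega^2-m^2},$$
where the constant vector $u_*$ is chosen so that $u_0\neq0$. This plane wave solves $D_mu_0=\Omega u_0$. Put $u=(1+R_0(\Omega)V)^{-1}u_0$. It is a bounded nonzero solution of $Hu=\Omega u$.

Let $\Omega=k\cdot\lambda$ and $G'=(1+VR_0^*)^{-1}G_k$. The resolvent identity gives
$$\operatorname{Im}\langle G_k,RG_k\rangle=\operatorname{Im}\langle G',R_0G'\rangle.$$
The right side is a positive multiple of the integral, over the sphere $|p|=\varkappa$, of the squared norm of the projection of $\widehat{G'}(p)$ on $\ker(\alpha\cdot p+m\beta-\Omega)$. This projection is continuous in $p$, and $\langle u,G_k\rangle=\langle u_0,G'\rangle$ is one of its components at one point. Thus
$$\langle u,G_k\rangle\ne0\quad\Longrightarrow\quad\Gamma_k>0.\tag{6.6}$$

Place the origin outside $\operatorname{supp}V$, at a point where $u$ and all the $\phi_j$ are nonzero. By Lemma 6.1, choose $W$ such that
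$$g^*u(0)\ne0,\qquad g^*\phi_j(0)\ne0\ \text{ for all }j,\qquad\int F_4(\chi)\ne0.\tag{6.7}$$

*Analyticity.* For $0\le\tau\le1-\mu_0\varepsilon$, define $\phi_l(\tau)$ and $G_l(\tau)$, for $l\prec k$, and $G_k(\tau)$ by (1.1), using $V_\tau$, $\lambda(\tau)$ and $\phi_j(\tau)$. Define $u(\tau)$ as above for $V_\tau$, at the frequency $k\cdot\lambda(\tau)$. Step 3 shows that all the inverses involved exist. Set
$$\mathcal A(\tau)=\langle u(\tau),G_k(\tau)\rangle.$$
The $\phi_j(\tau)$ are not normalized, but this only multiplies $\mathcal A$ by a nonzero factor.

The potential $V_\tau$ is affine in $\tau$ and has fixed compact support. The kernel of $R_0(\Omega)$ and the plane wave $u_0$ are analytic in $\Omega$. So, near any value of $\tau$, the $\phi_l(\tau)$ and $G_l(\tau)$ are real analytic with values in $e^{-c|x|}L^\infty$ for some $c>0$. Likewise $u(\tau)$ is real analytic with values in $e^{c|x|/2}L^\infty$. Hence $\mathcal A$ is real analytic.

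*The limit $\varepsilon\to0$.* Take $\tau=1-\mu\varepsilon$, and put
$$\hat\phi_l=\varepsilon^{|l|}\widetilde{\phi_l(\tau)},\qquad\hat G_l=\varepsilon^{|l|}\widetilde{G_l(\tau)}.$$
We claim that, for $l\prec k$, the function $\hat\phi_l$ is bounded in $L^3\cap L^\infty$ and converges in $L^\infty$ to a multiple $c_l\chi$. For $l=\mathbf e_j$ this is (6.5), with $c_{\mathbf e_j}=c_j$.

Suppose that the claim holds for all indices preceding $l$. In (1.1), $G_l$ is a finite sum of multilinear expressions in at least three functions $\phi_{l'}$, whose degrees $|l'|$ add up to $|l|$. So $\hat G_l$ is the same expression in the $\hat\phi_{l'}$. It is bounded in $L^1\cap L^\infty$, and it converges in $L^2\cap L^\infty$ to
$$G_l^\infty=[z^l]\,N\Big(\chi\sum_{l'\prec l}z^{l'}c_{l'}\Big).$$
Formula (6.4), in case (a) with $\psi^0=-\mathsf RG_l(\tau)$, reads
$$\hat\phi_l=-\varepsilon\tilde{\mathsf R}\hat G_l+\tilde{\mathsf R}wM_\varepsilon w\tilde{\mathsf R}\hat G_l.$$
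The first term tends to $0$ in $L^3\cap L^\infty$ by (6.3). By the symmetric form of (6.1), and because the kernel of $A$ lies in $L^1+L^2$, we have $w\tilde{\mathsf R}\hat G_l\to wAG_l^\infty$ uniformly. Since $Awh=-\chi$, Lemma 6.2 proves the claim, with
$$c_l=\frac{\langle\chi,G_l^\infty\rangle}{d(l\cdot\lambda)}.\tag{6.8}$$

Define $c_k$ by the same formula. By (6.4) in case (c), $\varepsilon\widetilde{u(\tau)}$ converges in $L^\infty$ to $\chi\,g^*u(0)/d(k\cdot\lambda)$. Therefore
$$\varepsilon^{|k|-2}\mathcal A(1-\mu\varepsilon)=\big\langle\varepsilon\widetilde{u(\tau)},\hat G_k\big\rangle\longrightarrow\overline{g^*u(0)}\;c_k.\tag{6.9}$$

*The limit is not zero.* By gauge invariance, for a complex number $b$,
$$\langle\chi,N(b\chi)\rangle\sim\sum_{q\ge1}\gamma_q|b|^{2q}b,\qquad\gamma_q=(2q+2)\int F_{2q+2}(\chi)\,dx\in\mathbb R,$$
and $\gamma_1\ne0$ by (6.7). Put $c=(c_1,\dots,c_n)$. Then (6.8) gives $c_l=c^lQ_l(\nu,\lambda)$, where $Q_{\mathbf e_j}=1$ and
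$$Q_l=\frac1{\nu+\|\chi\|_2^2\,l\cdot\lambda}\sum_{q\ge1}\gamma_q\sum Q_{l_0}\cdots Q_{l_{2q}}.$$
The inner sum runs over the tuples in $\mathcal K$ for which $z^{l_0}\cdots z^{l_q}\,\overline{z^{l_{q+1}}\cdots z^{l_{2q}}}=z^l$ as monomials.

Regard $Q_k$ as a rational function of independent variables $(\nu,\lambda)$. At $\lambda=0$ it is a polynomial in $1/\nu$ of degree at most $p=(|k|-1)/2$. The terms of degree $p$ are those which use only $q=1$ at every stage, and each of them equals $(\gamma_1/\nu)^p$. There is at least one such term. Indeed, if $|l|\ge3$, we can choose $l_j>0>l_{j'}$ and write $z^l=z^{l-\mathbf e_j+\mathbf e_{j'}}z_j\bar z_{j'}$. Hence $Q_k$ is not the zero function.

Some coefficient of the numerator of $Q_k$, viewed as a polynomial in $\nu$, is thus a nonzero polynomial in $\lambda$. By Lemma 6.3 we can perturb $V$ slightly, away from the origin, so that this coefficient does not vanish at its eigenvalues. We keep $W$ fixed. Assumption 1.3 and (6.7) persist, and the preceding computation applies to the new potential.

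Now choose $\mu\ge\mu_0$ with $Q_k(\nu,\lambda)\ne0$. By (6.7), the limit (6.9) is not zero. For some fixed small $\varepsilon$, the analytic function $\mathcal A$ is therefore not identically zero on $[0,1-\mu\varepsilon]$. So $\mathcal A(\tau)\neq0$ for all small $\tau>0$. By (6.6), $\Gamma_k>0$ for the potentials $V+\tau W_\varepsilon$, and these tend to $V$ as $\tau\to0$. This proves Theorem 1.2. ∎

## Appendix. Proof of Proposition 1.3: an exceptional potential

The cancellation used here is classical; see [CG] and [DO]. Related solutions with two frequencies appear in [BCo].

Let $\mathcal C\psi=i\beta\alpha_2\bar\psi$ be charge conjugation. It is an antilinear isometric involution which commutes with the $\alpha_a$ and anticommutes with $\beta$. Take $V=-\frac m2\varphi(x/L)\beta$, where $\varphi\in C_c^\infty$, $0\le\varphi\le1$ and $\varphi=1$ on $B$. Then $\mathcal CH=-H\mathcal C$, and
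$$H^2=-\Delta+m^2\big(1-\tfrac12\varphi(x/L)\big)^2+O(1/L).$$
For large $L$, the bottom of the spectrum of $H^2$ lies in $(0,m^2)$. So $H$ has an eigenvector $\phi$ with eigenvalue $\lambda\neq0$, and $H\mathcal C\phi=-\lambda\mathcal C\phi$.

For $a>0$, the function
$$\psi(t)=a\big(e^{-i\lambda t}\phi+e^{i\lambda t}\mathcal C\phi\big)$$
solves the linear equation and satisfies $\mathcal C\psi=\psi$. This identity forces $\psi^*\beta\psi=0$ pointwise. Hence $\psi$ also solves (NLDE).

Its components on $\phi$ and $\mathcal C\phi$ have constant nonzero modulus, and their ratio $e^{2i\lambda t}$ has no limit. So $\psi(t)-e^{-i\theta(t)}S$ cannot tend weakly to zero, whatever the function $\theta$ and the fixed profile $S$. A dispersive wave does tend weakly to zero, which completes the proof. ∎
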